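\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}

\title{Uniqueness for the mean-field equation of order $n$\\ on arbitrary bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Hs}{\mathcal{H}}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We study the mean-field equation
$$(-\Delta)^\frac n2 u=\rho\frac{e^u}{\int_\Omega e^u dx}$$
on an arbitrary bounded open set $\Omega\subset\R^n$, $n\ge4$. The operator is the spectral power of the Dirichlet Laplacian, which is non-local for odd $n$ and carries Navier conditions for even $n$. We prove that for every $\rho\le n!\,|S^n|$ there is exactly one solution, that it is non-degenerate, and that this range is optimal on every domain. This extends Suzuki's planar uniqueness theorem to all dimensions $n\geq 4$. The main tool is an a priori estimate which does not depend on the domain.
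\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^n$ be a bounded open set and let $A=-\Delta$ be its Dirichlet Laplacian. For $\rho>0$ we study the equation
\begin{equation}\label{eq0}
A^{\frac n2}u=\rho\frac{e^u}{\int_\Omega e^udx}\quad\text{in }\Omega,
\end{equation}
where the power is defined by the spectral theorem. If $n$ is even and $\Omega$ is smooth, this is the polyharmonic equation with the Navier conditions $u=\Delta u=\dots=\Delta^{n/2-1}u=0$ on $\partial\Omega$. If $n$ is odd the equation is non-local. We write $f=\rho e^u/\int_\Omega e^u$, and we call $u$ a solution if $u\in L^\infty(\Omega)$ and $u=A^{-n/2}f$. The solutions are the critical points of
$$J_\rho(u)=\frac12\|u\|^2-\rho\log\int_\Omega e^udx,\qquad u\in\Hs:=D(A^{n/4}),\quad \|u\|:=\|A^{n/4}u\|_{L^2}.$$
The critical value of the parameter is
$$\rho_n:=n!\,|S^n|,\qquad\text{so that }\rho_1=2\pi,\quad\rho_2=8\pi,\quad\rho_4=64\pi^2.$$

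\medskip

For $n=2$, solutions exist when $\rho<8\pi$ \cite{CLMP,Kie}, and Suzuki \cite{Suz} proved that they are unique and non-degenerate on simply connected domains. Chang, Chen and Lin \cite{CCL} included $\rho=8\pi$, and Bartolucci and Lin \cite{BL} removed the topological assumption; see also \cite{BJL,GM}. These proofs rest on Bol's isoperimetric inequality for conformal metrics on surfaces.

For $n=1$, DelaTorre, Hyder, Martinazzi and Sire \cite{DHMS} considered the half-Laplacian on an interval, with zero exterior data, and showed that solutions exist precisely for $\rho<2\pi$. They expected Suzuki's theorem to have a non-local counterpart, and they designed their methods with higher-dimensional equations in view.

In higher dimensions the work on bounded domains has concentrated on blow-up and existence. For the Navier problem in $\R^4$ see Wei \cite{Wei}, the sharp estimates of Lin and Wei \cite{LW}, and the degree formula of Lin, Wei and Wang \cite{LWW}. On smooth domains of $\R^4$ their analysis gives compactness and existence up to $\rho=64\pi^2$. For Dirichlet conditions see \cite{RW,MP}. Higher-order versions of Bol's inequality were obtained in \cite{LiW,GH} for radial metrics on $\R^n$. We know of no uniqueness theorem up to $\rho_n$ on a general domain, in any dimension $n\ge3$.

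\medskip

Our first result bounds all solutions up to the critical value, with a constant that depends neither on $\Omega$ nor on $n$.

\begin{trm}\label{trm1}
Let $n\ge4$ and let $\Omega\subset\R^n$ be bounded and open. Every solution of \eqref{eq0} with $0<\rho\le\rho_n$ satisfies $0\le u\le4$.
\end{trm}

The proof gives more: the rearrangement of $f$ is less concentrated than an explicit profile (Proposition \ref{barrier}). This estimate takes the place of Bol's inequality and leads to our main result.

\begin{trm}\label{trm2}
Let $n\ge4$ and let $\Omega\subset\R^n$ be bounded and open.
\begin{itemize}
\item[(i)] For every $\rho\in(0,\rho_n]$, Problem \eqref{eq0} has exactly one solution $u_\rho$. It minimizes $J_\rho$, and it is non-degenerate:
$$J_\rho''(u_\rho)[\psi,\psi]\ge\tfrac1{100}\|\psi\|^2\quad\text{for every }\psi\in\Hs.$$
\item[(ii)] There is $\rho^*>\rho_n$, depending on $\Omega$, such that \eqref{eq0} has at least two solutions for almost every $\rho\in(\rho_n,\rho^*)$.
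\end{itemize}
\end{trm}

Thus $\rho_n$ is the exact threshold for uniqueness on every domain. No regularity, connectedness or symmetry of $\Omega$ is assumed. In contrast with the disc and with the interval of \cite{DHMS}, a solution always exists at the critical value.

The operator in \eqref{eq0} differs from the one in \cite{DHMS}, which acts on functions vanishing outside the domain. For that Dirichlet condition the same estimates give the following.

\begin{trm}\label{trm3}
Let $n\geq 4$ and $0<\rho\le\rho_n$.
\begin{itemize}
\item[(i)] Let $B\subset\R^n$ be the unit ball. The problem
$$(-\Delta)^\frac n2u=\rho\frac{e^u}{\int_Be^udx}\ \text{ in }B,\qquad u=0\ \text{ in }\R^n\setminus B$$
has exactly one bounded radial solution in $H^{n/2}(\R^n)$.
\item[(ii)] If $\Omega\subset\R^4$ is smooth and bounded, the problem $\Delta^2u=\rho e^u/\int_\Omega e^u$, with $u=\partial_\nu u=0$ on $\partial\Omega$, has at most one non-negative classical solution.
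\end{itemize}
\end{trm}

For even $n$, every bounded solution in (i) is radial by \cite{BGW}. Our estimates do not reach the case $n=3$ of these theorems, nor the Dirichlet problem on general domains beyond (ii).

\medskip

The proof has three parts. First, symmetrization turns \eqref{eq0} into a non-local differential inequality in one variable. This inequality is exact for the standard bubble on $\R^n$, and it retains a gain coming from the boundary condition. Second, we slide a family of barriers from highly concentrated bubbles to a rather flat profile; the gain is what makes this possible when $\rho=\rho_n$. Third, we prove a Poincar\'e inequality for all weights below the final profile.

Several ingredients are classical. The symmetrization is Talenti's \cite{Tal}. Comparison of mass functions is used for second-order problems in \cite{Ban,DN}. The splitting into two balls, which we need for $n=4$, follows the idea of \cite{Tal2}; see also \cite{GL}. The numerical constants are checked in the Appendix, and they require only a pocket calculator.

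\section{Preliminaries}

From now on $n\ge4$, $s=n/2$, $B$ is the unit ball and $\omega=|B|$. Then
$$\rho_n=2(4\pi)^s\Gamma(s+1)=2\cdot4^s\,\Gamma(s+1)^2\,\omega.$$
Since \eqref{eq0} is invariant under dilations, we assume $|\Omega|=\omega$. We denote by $g^*$ the symmetric decreasing rearrangement of $|g|$. Radial functions are regarded as functions of $t=|x|^2$, and a prime denotes $d/dt$.

Let $I_\alpha=(-\Delta)^{-\alpha/2}$ be the Riesz potential on $\R^n$, with $I_0$ the identity. The Dirichlet heat kernel lies between $0$ and the free one. Hence, for $g\ge0$ extended by zero,
\begin{equation}\label{dom}
0\le A^{-\alpha/2}g\le I_\alpha g,\qquad0\le\alpha<n.
\end{equation}
We use the following form of Talenti's theorem \cite{Tal}.

\begin{lemma}\label{talenti}
Let $\psi\in H^1_0(\Omega)$ with $-\Delta\psi=w\in L^2(\Omega)$, and let $\Psi=(\psi_+)^*$. Then $\Psi$ is locally absolutely continuous on $(0,1]$, $\Psi(1)=0$, and for a.e.\ $t$
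$$-\Psi'(t)\le\frac1{4s\omega t^s}\int_{\{\psi>\Psi(t)\}}w_+\,dx,\qquad|\{\psi>\Psi(t)\}|\le\omega t^s.$$
In particular $(A^{-1}g)^*\le A_B^{-1}g^*$ for $g\ge0$, where $A_B$ is the Dirichlet Laplacian of $B$.
\end{lemma}

Define the symmetric kernel
\begin{equation}\label{K}
K(t,\tau):=(s-1)^2\int_{\max(t,\tau)}^\infty\Big(1-\frac tR\Big)^{s-2}\Big(1-\frac\tau R\Big)^{s-2}\frac{dR}{R^3}=\frac{h(t/\tau)}{\tau^2},
\end{equation}
where
$$h(y):=(s-1)^2\int_0^{\min(1,1/y)}\xi(1-\xi)^{s-2}(1-y\xi)^{s-2}d\xi.$$
The function $h$ is positive and non-increasing, and $h(0)=\frac{s-1}s$. If $s\le3$, it is concave on $[0,1]$.

\begin{lemma}\label{kernel}
Let $L(t,\tau)$ be the mean of $\log|x-y|^2$ over $|y|^2=\tau$, where $|x|^2=t$. Then
\begin{equation}\label{dL}
\partial_tL(t,\tau)=\int_\tau^\infty K(t,\xi)\,d\xi.
\end{equation}
Moreover $\int_0^\infty K(t,\tau)d\tau=1/t$, $K(1,\tau)=h(\tau)$ and $\int_0^1h=\frac12$.
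\end{lemma}

\begin{proof}
For $R\ge\max(t,\tau)$ consider Boggio's function
$$\mathcal G_R(x,y):=\int_0^{\theta_R}\frac{v^{s-1}}{(1+v)^s}dv,\qquad\theta_R:=\frac{(R-t)(R-\tau)}{R|x-y|^2}.$$
It vanishes for $R=\max(t,\tau)$, and
$$\partial_R\mathcal G_R=\frac{(R-t)^{s-1}(R-\tau)^{s-1}}R\cdot\frac{R^2-t\tau}{(R^2-2R\,x\cdot y+t\tau)^s}.$$
The last factor is $R^{2-2s}$ times a Poisson kernel with mean $1$. So the mean of $\mathcal G_R$ over $|y|^2=\tau$ is
\begin{equation}\label{meanG}
\int_{\max(t,\tau)}^R\Big(1-\frac tr\Big)^{s-1}\Big(1-\frac\tau r\Big)^{s-1}\frac{dr}r.
\end{equation}
As $R\to\infty$ we have $\mathcal G_R=\log R-\log|x-y|^2+\text{const}+o(1)$. Therefore
$$\partial_tL=(s-1)\int_{\max(t,\tau)}^\infty\Big(1-\frac tr\Big)^{s-2}\Big(1-\frac\tau r\Big)^{s-1}\frac{dr}{r^2},$$
which is \eqref{dL}. Taking $\tau=0$ gives $\int_0^\infty K(t,\cdot)=1/t$. Finally $K(1,\tau)=K(\tau,1)=h(\tau)$, and both $\int_0^1K(1,\cdot)$ and $\int_1^\infty K(1,\cdot)$ equal $\int_0^1h$.
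\end{proof}

For a function $m$ on $[0,1]$ with $0\le m(t)\le Ct^s$ we set
$$\Lambda m(t):=n\int_0^1K(t,\tau)m(\tau)\,d\tau.$$
This is continuous on $[0,1]$ and increasing in $m$. The integral stops at $\tau=1$, whereas on $\R^n$ it would extend to $\infty$. This is the gain mentioned in the Introduction.

\begin{prop}\label{diffineq}
Let $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ be non-negative and $f=\rho e^u/\int_\Omega e^u$. Assume that $-\Delta u=w\in L^2(\Omega)$ with $w\le A^{1-s}f$. Set
\begin{equation}\label{pm}
p:=\frac\omega{\rho_n}f^*,\qquad m(t):=\int_0^tp(\tau)\,d(\tau^s)=\frac1{\rho_n}\int_{|x|^2<t}f^*dx.
\end{equation}
Then $m(1)=\rho/\rho_n$ and
\begin{equation}\label{sub}
-\frac{p'}p\le\Lambda m\quad\text{a.e.\ in }(0,1).
\end{equation}
\end{prop}

\begin{proof}
Let $\sigma$ be the uniform probability measure on $\partial B$, and $\nu:=f^*dx-\rho\,\sigma$. By Newton's theorem, $I_2\nu$ equals $A_B^{-1}f^*$ in $B$ and vanishes outside. Let $S\subset\Omega$ with $|S|\le\omega t^s$. By \eqref{dom}, the Riesz rearrangement inequality and Lemma \ref{talenti},
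$$\int_Sw_+\le\int_SI_{n-4}(A^{-1}f)\le\int_{|x|^2<t}I_{n-4}(I_2\nu)=\int_{|x|^2<t}I_{n-2}\nu.$$
The kernel of $I_{n-2}$ is $\frac{8s(s-1)}{\rho_n}|x|^{-2}=\frac n{\rho_n}\Delta\log|x|^2$. Hence $I_{n-2}\nu=\Delta V$ with
$$V(t)=n\int_0^1\big(L(t,\tau)-L(t,1)\big)\,dm(\tau).$$
By \eqref{dL} we have $V'=\Lambda m$, so $\int_Sw_+\le4s\omega t^s\Lambda m(t)$. Since $\log p-u^*$ is constant, Lemma \ref{talenti} gives \eqref{sub}.
\end{proof}

\section{Proof of Theorem \ref{trm1}}

For $\delta>0$ and $\ve\ge0$ let
$$z(t):=\frac{\delta+t}{\delta+1},\qquad b(t):=\int_0^tz(\tau)^{-n}d(\tau^s),\qquad a:=b(1),$$
$$P:=\frac{z^{-n}+\ve}{a+\ve},\qquad M(t):=\int_0^tP\,d(\tau^s)=\frac{b(t)+\ve t^s}{a+\ve}.$$
Thus $P$ is a bubble plus a constant, normalized so that $M(1)=1$. With $\delta_*:=\frac{(s-1)^2}{s+1}$, we write $\bar P,\bar M$ for the functions corresponding to
$$(\bar\delta,\bar\ve):=\begin{cases}(4/5,\ 5/4)&n=4,\\(6/5,\ 5/4)&n=5,\\(1,\ 5/4)&n=6,\\(\delta_*,\ 0)&n\ge7.\end{cases}$$

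\begin{prop}\label{barrier}
Let $p>0$ be bounded and locally absolutely continuous on $(0,1]$, and let $m(t)=\int_0^tp\,d(\tau^s)$. If $m(1)\le1$ and \eqref{sub} holds, then $p/\bar P$ is non-decreasing and $m\le\bar M$.
\end{prop}

\begin{proof}
We call $(\delta,\ve)$ \emph{admissible} if $\Lambda M<-P'/P$ on $[0,1]$, that is, if
\begin{equation}\label{adm}
\Phi(t):=\frac{\delta+t}n\Lambda M(t)<\frac1{1+\ve z(t)^n}\quad\text{on }[0,1].
\end{equation}

\noindent\textbf{Step 1} It suffices to find a connected set of admissible pairs containing $(\bar\delta,\bar\ve)$ and all $(\delta,0)$ with $\delta$ small.

Within such a set, consider the pairs for which
\begin{equation}\label{cl}
\Lambda m\le-P'/P\quad\text{on }[0,1].
\end{equation}
They form a relatively closed subset. If \eqref{cl} holds, then $p/P$ is non-decreasing by \eqref{sub}. Hence so is $m/M$, and $m\le m(1)M\le M$. Consequently $\Lambda m\le\Lambda M<-P'/P$ on $[0,1]$, and the subset is also relatively open.

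It is non-empty. Indeed, $m\le1$ and Lemma \ref{kernel} give $\max_{[0,1]}t\Lambda m(t)<n$. So $(\delta+t)\Lambda m\le n$ for small $\delta$, which is \eqref{cl} for $(\delta,0)$. Therefore \eqref{cl} holds at $(\bar\delta,\bar\ve)$, and the conclusion follows as above.

\medskip

\noindent\textbf{Step 2} We collect some identities.

The logarithmic potential of the uniform measure on $S^n$ is constant on $S^n$. By stereographic projection, $\int_0^\infty L(t,\tau)\,db(\tau)=b(\infty)\log(\delta+t)+\text{const}$. By \eqref{dL},
\begin{equation}\label{bubble}
\int_0^\infty h(t/\tau)\frac{b(\tau)}{\tau^2}d\tau=\frac{b(\infty)}{\delta+t}.
\end{equation}
Integrating the derivatives of $t^{s-1}z^{1-n}$ and $t^sz^{1-n}$ over $(0,1)$ gives
\begin{equation}\label{moments}
\int_0^1\frac{db}t=\frac{s(a+1+\delta)}{(s-1)\delta},\qquad\int_0^1t\,db=\frac{s(\delta a-1-\delta)}{s-1}.
\end{equation}
Since $\Lambda M(0)=2(s-1)\int_0^1(t^{-1}-1)dM$, we obtain
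\begin{equation}\label{Phi0}
\Phi(0)=1-\frac{s-1}s\delta+\frac{1+\delta+\ve(\delta-1)}{a+\ve}.
\end{equation}
The substitution $1-\xi=t/z$ gives $a=\frac{1+\delta}\delta E$, where by Jensen's inequality
\begin{equation}\label{E}
E:=s\int_0^1(1-\xi)^{s-1}\Big(1+\frac\xi\delta\Big)^{s-1}d\xi\ge\Big(1+\frac1{(s+1)\delta}\Big)^{s-1}\ge1+\frac{s-1}{(s+1)\delta}.
\end{equation}
The last inequality is strict if $s>2$.

\medskip

\noindent\textbf{Step 3} The pair $(\delta,0)$ is admissible for $\delta<\delta_*$, and also for $\delta=\delta_*$ if $n\ge5$.

For $\ve=0$, \eqref{bubble} gives
$$\Phi(t)=\frac{b(\infty)}a\cdot\frac{\int_0^1h(t/\tau)b(\tau)\tau^{-2}d\tau}{\int_0^\infty h(t/\tau)b(\tau)\tau^{-2}d\tau}.$$
The factor $h(t/\tau)$ is non-decreasing in $\tau$, and it is constant when $t=0$. Hence $\Phi(t)\le\Phi(0)$. By \eqref{Phi0}, $\Phi(0)=1+\delta\big(\frac1E-\frac{s-1}s\big)$, and \eqref{E} gives $E>\frac s{s-1}$ in the stated range. This proves the proposition for $n\ge7$.

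\medskip

\noindent\textbf{Step 4} For $n=4,5,6$ let $\delta_0=\frac14,\frac35,1$ respectively. Then $(\delta,\frac54)$ is admissible for $\delta_0\le\delta\le\bar\delta$.

Here $s\le3$, so $\Theta(t):=\int_1^\infty h(t/\tau)b(\tau)\tau^{-2}d\tau$ is concave and non-increasing on $[0,1]$. By \eqref{bubble},
$$\Lambda b=\frac{n\,b(\infty)}{\delta+t}-n\Theta.$$
Thus both $\Lambda b$ and $(\delta+t)\Lambda b$ are convex on $[0,1]$. Letting $\delta\to\infty$ shows that $\Lambda(t^s)$ is convex too.

For non-decreasing $g$, Chebyshev's integral inequality and Lemma \ref{kernel} give $\Lambda g(1)=n\int_0^1hg\le s\int_0^1g$. In particular $\Lambda(t^s)\le2(1-t)+\frac s{s+1}t$. Bounding $(\delta+t)\Lambda b$ by its chord, we find
\begin{equation}\label{quad}
\Phi(t)\le(1-t)\Phi(0)+t\,\Phi_1+\gamma\,t(1-t),
\end{equation}
where, by \eqref{moments},
\begin{align*}
\Phi_1&:=\frac{1+\delta}2\int_0^1M\,dt=\frac{1+\delta}2\bigg(1-\frac{\frac s{s-1}(\delta a-1-\delta)+\frac s{s+1}\ve}{a+\ve}\bigg),\\
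\gamma&:=\frac{(s+2)\,\ve}{2s(s+1)(a+\ve)}.
\end{align*}
The right-hand side of \eqref{quad} is explicit. Lemma \ref{num1} in the Appendix shows that it is smaller than $1/(1+\frac54z^n)$.

\medskip

\noindent\textbf{Step 5} For $n=4,5,6$, the pair $(\delta_0,\ve)$ is admissible for $0\le\ve\le\frac54$.

Condition \eqref{adm} reads
$$(1+\ve z^n)\frac{\delta+t}n\big(\Lambda b+\ve\Lambda(t^s)\big)-(a+\ve)<0.$$
The left-hand side is convex in $\ve$, and it is negative at both endpoints by Steps 3 and 4. Steps 3, 5 and 4 together give the connected set required in Step 1.
\end{proof}

\noindent\emph{Proof of Theorem \ref{trm1} (completed).}
A solution is non-negative by \eqref{dom}, and $-\Delta u=A^{1-s}f$. So Propositions \ref{diffineq} and \ref{barrier} apply. Since $u^*(1)=0$,
$$\|u\|_{L^\infty}=\log\frac{p(0)}{p(1)}\le\log\frac{\bar P(0)}{\bar P(1)}=\log\frac{(1+1/\bar\delta)^n+\bar\ve}{1+\bar\ve}.$$
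The last quotient is less than $12$, $10$, $30$ for $n=4,5,6$, and less than $45$ for $n\ge7$ by Lemma \ref{num2}. Finally $\log45<4$.
\hfill$\square$

\section{Proof of Theorem \ref{trm2}}

Let $j$ be the first positive zero of the Bessel function $J_{s-1}$, so that $j^2$ is the first eigenvalue of $A_B$. By the Faber--Krahn inequality $A\ge j^2$. Hence $\Hs\subset D(A)$ and
\begin{equation}\label{FK}
j^{n-4}\int_\Omega|\Delta\psi|^2dx\le\|\psi\|^2\quad\text{for }\psi\in\Hs.
\end{equation}
We set
$$Y(t):=C_n\int_t^1(\tau^{1-s}-1)\,d\tau,\qquad C_n:=\frac{4^{s-1}\Gamma(s)^2}{(s-1)j^{n-4}}.$$

\begin{lemma}\label{point}
Let $\psi\in D(A)$ and $|\{\psi>0\}|\le\omega\ell^s$ with $0<\ell\le1$. Then for $0<t<\ell$
$$\rho_n\,(\psi_+)^*(t)^2\le j^{n-4}\,\ell^{2-s}\,Y(t/\ell)\int_{\{\psi>0\}}|\Delta\psi|^2dx.$$
\end{lemma}

\begin{proof}
Let $v$ be the rearrangement of $|\Delta\psi|\,1_{\{\psi>0\}}$. Integrating the inequality of Lemma \ref{talenti} from $t$ to $\ell$ gives
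$$(\psi_+)^*(t)\le\frac1{4s(s-1)}\int_0^\ell v(\tau)\big(\max(t,\tau)^{1-s}-\ell^{1-s}\big)\,d(\tau^s).$$
Apply the Cauchy--Schwarz inequality, rescale, and use the identity
$$\int_0^1\big(\max(t,\tau)^{1-s}-1\big)^2d(\tau^s)=2(s-1)\int_t^1(\tau^{1-s}-1)\,d\tau,$$
which follows by differentiating in $t$. The resulting constant is $\frac{\rho_n}{8s^2(s-1)\omega}=j^{n-4}C_n$.
\end{proof}

\begin{prop}\label{poincare}
For every $\psi\in D(A)$ there is $c\in\R$, depending only on $\psi$, such that
$$\int_\Omega f(\psi-c)^2dx\le0.99\,j^{n-4}\int_\Omega|\Delta\psi|^2dx$$
for every $f\ge0$ whose mass function $m$, defined by \eqref{pm}, satisfies $m\le\bar M$.
\end{prop}

\begin{proof}
By the Hardy--Littlewood inequality and $m\le\bar M$,
\begin{equation}\label{HL}
\int_\Omega f\phi^2dx\le\rho_n\int_0^1(\phi^*)^2dm\le\rho_n\int_0^1(\phi^*)^2d\bar M\quad\text{for every measurable }\phi.
\end{equation}

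Let $n\ge5$ and take $c=0$. Since $|\psi|\le A^{-1}|\Delta\psi|$, Lemma \ref{point} with $\ell=1$ gives $\rho_n(\psi^*)^2\le j^{n-4}Y\int_\Omega|\Delta\psi|^2$. We conclude by \eqref{HL}, because $\int_0^1Yd\bar M<0.99$ by Lemma \ref{num3}.

Let $n=4$. Now $\int_0^1Yd\bar M>1$, and we use the freedom in $c$. Put
$$Z(t):=\sqrt{Y(t)}=2\sqrt{t-1-\log t},\qquad\kappa:=Z(2/3),$$
$$\alpha_\pm^2:=\frac1{\rho_4}\int_{\{\pm\psi>0\}}|\Delta\psi|^2dx,\qquad|\{\pm\psi>0\}|=:\omega\ell_\pm^2,$$
with $\alpha_\pm\geq0$. Note that $\ell_+^2+\ell_-^2\le1$. Since $s=2$, the factor $\ell^{2-s}$ in Lemma \ref{point} equals $1$. Applying the lemma to $\pm\psi$, we get for $0<t<1$
$$|\{\pm\psi>\alpha_\pm Z(t)\}|\le\omega\ell_\pm^2t^2.$$
So $-\alpha_-Z(t)\le\psi\le\alpha_+Z(t)$ outside a set of measure at most $\omega t^2$. Choose $c:=\kappa(\alpha_+-\alpha_-)$. Outside that set,
$$\psi-c\le\alpha_+(Z(t)-\kappa)+\alpha_-\kappa,\qquad c-\psi\le\alpha_-(Z(t)-\kappa)+\alpha_+\kappa.$$
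By the Cauchy--Schwarz inequality,
$$(\psi-c)^*(t)^2\le(\alpha_+^2+\alpha_-^2)\big((Z(t)-\kappa)_+^2+\kappa^2\big).$$
We conclude by \eqref{HL}, because $\kappa^2+\int_0^1(Z-\kappa)_+^2d\bar M<0.99$ by Lemma \ref{num3}.
\end{proof}

\noindent\emph{Proof of Theorem \ref{trm2} (completed).}

\noindent\textbf{Step 1} Uniqueness and non-degeneracy.

Let $u_1,u_2$ be solutions with the same $\rho\le\rho_n$, and let $f_1,f_2$ be their right-hand sides. By Propositions \ref{diffineq} and \ref{barrier}, Proposition \ref{poincare} applies to both $f_1$ and $f_2$. Put $\psi=u_1-u_2$. Then $\log(f_1/f_2)=\psi-c_0$ for a constant $c_0$, and
$$f_1-f_2=g\,(\psi-c_0),\qquad g:=\int_0^1f_1^\theta f_2^{1-\theta}d\theta\le\frac{f_1+f_2}2.$$
As $f_1$ and $f_2$ have the same integral, $\int_\Omega g(\psi-c_0)=0$. So $c_0$ minimizes $c\mapsto\int_\Omega g(\psi-c)^2$. With $c$ as in Proposition \ref{poincare},
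\begin{align}
\int_\Omega(f_1-f_2)\psi\,dx=\int_\Omega g(\psi-c_0)^2dx&\le\int_\Omega\frac{f_1+f_2}2(\psi-c)^2dx\notag\\
&\le0.99\,j^{n-4}\int_\Omega|\Delta\psi|^2dx.\label{contr}
\end{align}
The left-hand side equals $\|\psi\|^2$, so $\psi=0$ by \eqref{FK}. Similarly, at a solution $u$ and for every $\psi\in\Hs$,
$$J_\rho''(u)[\psi,\psi]=\|\psi\|^2-\min_{c\in\R}\int_\Omega f(\psi-c)^2dx\ge\tfrac1{100}\|\psi\|^2.$$

\noindent\textbf{Step 2} Existence and minimality.

Adams' theorem \cite{Ada} states that
$$\int_\Omega\exp\Big(\frac{(2\pi)^n}\omega|I_{n/2}g|^2\Big)dx\le C\quad\text{if }\|g\|_{L^2(\Omega)}\le1.$$
Since $(2\pi)^n/\omega=\rho_n/2$, it follows from \eqref{dom} and Young's inequality that
$$\log\int_\Omega e^udx\le\frac{\|u\|^2}{2\rho_n}+C\quad\text{for }u\in\Hs.$$
In particular $J_\rho$ is smooth, and $u\mapsto e^u$ is continuous from the weak topology on bounded subsets of $\Hs$ into $L^2$. The operator $A^{-s}=A^{\frac12-s}A^{-\frac12}$ is compact from $L^2$ to $L^\infty$, because $A^{-1/2}$ is compact on $L^2$ and the kernel of $A^{\frac12-s}$ is at most $C|x-y|^{-1}$. Hence critical points of $J_\rho$ are solutions.

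For $\rho<\rho_n$, $J_\rho$ is coercive and has a minimizer $u_\rho$. By Theorem \ref{trm1}, a sequence $u_{\rho^k}$ with $\rho^k\uparrow\rho_n$ converges in $L^\infty\cap\Hs$. Its limit is a solution for $\rho=\rho_n$ and minimizes $J_{\rho_n}$. This proves (i).

\medskip

\noindent\textbf{Step 3} $J_\rho$ is unbounded below for $\rho>\rho_n$.

Fix $x_0\in\Omega$, and for small $r$ let $g_r=1_{B_r(x_0)}/|B_r|$ and $E_r=\int_\Omega g_rA^{-s}g_r$. By the maximum principle, near $x_0$ the Dirichlet heat kernel differs from the free one by a bounded amount. Hence
$$E_r\ge\frac1{(4\pi)^s\Gamma(s)}\int_{r^2}^1e^{-r^2/\tau}\frac{d\tau}\tau-C\ge\frac{2n}{\rho_n}\log\frac1r-C.$$
By Jensen's inequality on $B_r(x_0)$,
$$J_\rho(\rho A^{-s}g_r)\le-\frac{\rho^2}2E_r-\rho\log|B_r|\le n\rho\Big(1-\frac\rho{\rho_n}\Big)\log\frac1r+C\to-\infty.$$

\noindent\textbf{Step 4} Proof of (ii).

Let $u_0=u_{\rho_n}$. By non-degeneracy there are $r,\eta>0$ and $\rho^*>\rho_n$ such that
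$$J_\rho(u)\ge J_\rho(u_0)+\eta\quad\text{for }\|u-u_0\|=r,\ \rho\in[\rho_n,\rho^*].$$
Minimizing in this ball gives a solution at a level at most $J_\rho(u_0)$.

Fix $\rho'\in(\rho_n,\rho^*)$. Since $J_\rho/\rho$ is non-increasing in $\rho$, Step 3 gives a point $u_1$ outside the ball with $J_\rho(u_1)<J_\rho(u_0)$ for all $\rho\in[\rho',\rho^*]$. We now use Struwe's monotonicity trick in the form of \cite[Theorem 1.1]{Jea}. It applies to $C^1$ families $F_1-\lambda F_2$ with $F_2\geq0$ coercive and a mountain-pass geometry between two fixed points. For almost every $\lambda>0$ in the given range, it yields a bounded Palais--Smale sequence at the mountain-pass level. The family $J_\rho/\rho$ has this form, with $F_2=\|u\|^2$ and $\lambda=\frac1{\rho_n}-\frac1{2\rho}$.

By the compactness in Step 2, bounded Palais--Smale sequences have convergent subsequences. So for almost every $\rho\in(\rho',\rho^*)$ there is a second solution, at a level at least $J_\rho(u_0)+\eta$. Since $\rho'$ is arbitrary, (ii) follows.
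\hfill$\square$

\section{Proof of Theorem \ref{trm3}}

(i) By Boggio's formula, which holds for all real orders \cite{AJS}, the bounded solutions are the fixed points of
$$u(x)=\frac n{\rho_n}\int_B\mathcal G_1(x,y)f(y)\,dy,\qquad f=\rho\frac{e^u}{\int_Be^u}.$$
Let $u$ be a radial solution and $m(t)=\rho_n^{-1}\int_{|x|^2<t}f$. Differentiating \eqref{meanG} gives
$$-u'(t)=n\int_0^1K_1(t,\tau)m(\tau)\,d\tau,$$
where $K_1$ is defined as in \eqref{K} with the integral stopped at $R=1$. Hence $0\le-u'\le\Lambda m$. So $f=f^*$, \eqref{sub} holds, and Proposition \ref{barrier} applies.

As before we get $0\le u\le4$ for all $\rho\le\rho_n$. The integral operator is compact on radial functions in $C(\bar B)$, so Schaefer's fixed-point theorem gives existence.

If $\psi$ is the difference of two radial solutions, then $\psi\in D(A_B)$ and \eqref{contr} holds. Its left-hand side is $\mu(s)$, where $\mu(\theta):=\int_{\R^n}|\xi|^{2\theta}|\hat\psi|^2d\xi$. The function $\mu$ is log-convex and $\mu(1)\ge j^2\mu(0)$. Hence $\mu(s)\ge j^{n-4}\mu(2)$, and \eqref{contr} forces $\psi=0$.

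\medskip

(ii) If $u\ge0$ and $u=\partial_\nu u=0$ on $\partial\Omega$, then $\Delta u=\partial^2_\nu u\ge0$ on $\partial\Omega$. The maximum principle gives $-\Delta u\le A^{-1}f$, so Propositions \ref{diffineq} and \ref{barrier} apply. For the difference $\psi$ of two such solutions, the left-hand side of \eqref{contr} is $\int_\Omega|\Delta\psi|^2$. Hence $\psi=0$.
\hfill$\square$

\section{Appendix}

Here we check the numerical inequalities used above.

\begin{lemma}\label{num1}
Let $n\in\{4,5,6\}$, $\ve=\frac54$ and $\delta_0\le\delta\le\bar\delta$. Then the right-hand side of \eqref{quad} is less than $1/(1+\frac54z^n)$ on $[0,1]$.
\end{lemma}

\begin{proof}
In this range the expressions for $\Phi(0)$, $\Phi_1$ and $\gamma$ are decreasing in $a$, so lower bounds for $E$ suffice.

For $n=4$ we have $E=1+\frac1{3\delta}$. With $D=4+16\delta+27\delta^2$,
$$\Phi(0)=1-\frac{\delta(4+22\delta-27\delta^2)}{2D},\qquad\Phi_1=\frac{(1+\delta)(4+8\delta+9\delta^2)}{2D},\qquad\gamma=\frac{5\delta^2}D.$$

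For $n=5$ and $\delta\le\frac65$ we have $E\ge(1+\frac2{7\delta})^{3/2}\ge1+\frac9{20\delta}$; by convexity it is enough to check the last inequality at $\delta=\frac65$. With $D=9+29\delta+45\delta^2$,
$$\Phi(0)\le1-\frac{\delta(27+112\delta-90\delta^2)}{5D},\quad\Phi_1\le\frac{(1+\delta)(63+98\delta+85\delta^2)}{14D},\quad\gamma\le\frac{45\delta^2}{7D}.$$

We claim the following upper bounds on $[\delta_0,\bar\delta]$:
$$\begin{array}{c|ccc}&\Phi(0)&\Phi_1&\gamma\\\hline n=4&0.95&0.427&0.094\\n=5&0.93&0.439&0.086\end{array}$$
The expressions for $\gamma$ increase with $\delta$, so we evaluate them at $\bar\delta$. The other four bounds follow from the negativity of the cubics
\begin{align*}
n=4:\quad&27\delta^3-19.3\delta^2-2.4\delta+0.4,&&9\delta^3-6.058\delta^2-1.664\delta+0.584,\\
n=5:\quad&90\delta^3-96.25\delta^2-16.85\delta+3.15,&&85\delta^3-93.57\delta^2-17.234\delta+7.686.
\end{align*}
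Each is convex on $[\delta_0,\bar\delta]$ and negative at both endpoints.

Let $q(t)$ be the right-hand side of \eqref{quad} with the tabulated constants. Since $z$ increases with $\delta$, it remains to show that $q\,(1+\frac54z^n)<1$ for $\delta=\bar\delta$. The coefficients of this polynomial in the Bernstein basis $\binom{n+2}kt^k(1-t)^{n+2-k}$ are, to three decimals,
\begin{align*}
n=4:\quad&0.996,\ 0.960,\ 0.939,\ 0.941,\ 0.966,\ 0.994,\ 0.961,\\
n=5:\quad&0.986,\ 0.958,\ 0.940,\ 0.934,\ 0.945,\ 0.969,\ 0.995,\ 0.988.
\end{align*}
All are less than $1$, and the basis functions are non-negative with sum $1$.

For $n=6$ we have $\delta=1$ and $a=\frac{16}5$, which gives $\Phi(0)<0.79$, $\Phi_1<0.39$ and $\gamma<0.06$. Since $(\frac{1+t}2)^6\le(\frac{6+5t}{11})^5$, this case follows from the inequality for $n=5$.
\end{proof}

\begin{lemma}\label{num2}
For $n\ge7$ we have $\bar P(0)<18.5$ and $(1+1/\delta_*)^n<45$.
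\end{lemma}

\begin{proof}
Since $E\ge\frac s{s-1}$, we have $\bar P(0)\le N:=\frac{s-1}s(1+1/\delta_*)^{n-1}$. For $n=7,\dots,11$ the values of $N$ are less than $18.5$, $16.6$, $15.2$, $14.1$, $13.3$. For $s\ge6$,
$$\log N\le2+\frac5{s-1}+\frac2{(s-1)^2}-\frac1s<2.914<\log18.5.$$
Finally $(1+1/\delta_*)^n\le18.5\cdot\frac75\cdot1.72<45$.
\end{proof}

\begin{lemma}\label{num3}
For $n\ge5$ we have $\int_0^1Yd\bar M<0.99$. For $n=4$ we have $\kappa^2+\int_0^1(Z-\kappa)^2_+d\bar M<0.99$.
\end{lemma}

\begin{proof}
Note that $\int_0^1Yd\bar M=C_n\int_0^1\bar M(t)(t^{1-s}-1)\,dt$.

\medskip

\noindent\emph{Case $n=5$.} Here $j>4.49$ and $C_5=3\pi/j<2.1$. With $\delta=\frac65$,
$$\int_0^1t^{-1/2}db=\frac{5(1+\delta)(1+4\delta+6\delta^2)}{24\delta^3}<3.8301,\qquad\int_0^1t\,db=2a-\frac{11}3.$$
Hence $\int_0^1b\,(t^{-3/2}-1)dt=\int_0^1(2t^{-1/2}-3+t)\,db<3.9936-a$. The bound on $E$ in the proof of Lemma \ref{num1} gives $a\ge2.52$. Therefore
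$$\int_0^1Yd\bar M\le2.1\cdot\frac{3.9936-2.52+\frac54\cdot\frac3{14}}{2.52+\frac54}<0.98.$$

\noindent\emph{Case $n=6$.} Here $j>5.13$ and $C_6=32/j^2<1.22$. By \eqref{moments}, $\int_0^1(t^{-1}-2+t)\,db=\frac{16}5$. Therefore
$$\int_0^1Yd\bar M\le1.22\cdot\frac{\frac{16}5+\frac54\cdot\frac14}{\frac{16}5+\frac54}<0.97.$$

\noindent\emph{Case $n\ge7$.} The function $\bar M(t)/t^s=\int_0^1\bar P(t\xi)\,d(\xi^s)$ is log-convex and equals $1$ at $t=1$. By Lemma \ref{num2} it is at most $18.5^{1-t}$. As $(t-t^s)/(t-t^3)$ is increasing, the mean of $18.5^{1-t}$ with weight $t-t^s$ is at most
$$4\int_0^118.5^{1-t}(t-t^3)\,dt<4.81.$$
The first zero of $J_\nu$, minus $\nu$, increases with $\nu\geq0$ \cite{ML}, and the first zero of $J_{5/2}$ exceeds $5.76$. So $j\ge s+2.26$. Since $\int_0^1(t-t^s)dt=\frac{s-1}{2(s+1)}$, we get
$$\int_0^1Yd\bar M\le4.81\,k(s),\qquad k(s):=\frac{4^s\Gamma(s)^2}{8(s+1)(s+2.26)^{2s-4}}.$$
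Now $k(7/2)<0.2056$ and $k(4)<0.151$. For $s\ge7/2$,
$$\frac{k(s+1)}{k(s)}\le4\Big(\frac s{s+3.26}\Big)^2\Big(1-\frac1{s+3.26}\Big)^{2s-4}\le4\exp\Big(-2\,\frac{s+1.26}{s+3.26}\Big)<1.$$
Hence $\int_0^1Yd\bar M\le4.81\cdot0.2056<0.99$.

\medskip

\noindent\emph{Case $n=4$.} Here $\bar M=\frac{87.48}{71}\frac{t^2(t+2.4)}{(t+0.8)^3}+\frac{20}{71}t^2$. With $y=\frac{5t}{4+5t}$,
\begin{align*}
H(t)&:=-\int_0^t\bar M\,Y'd\tau\\
&=\frac{349.92}{71}\Big(\log\big(1+\tfrac{5t}4\big)-t-\frac y5+\frac{9y^2}5\Big)+\frac{40}{71}\Big(t^2-\frac23t^3\Big).
\end{align*}
To four decimals,
$$\begin{array}{c|cccc}t&2/3&2/5&1/5&1/20\\\hline Z(t)&0.5371&1.1248&1.7994&2.8606\\H(t)&1.2256&0.7502&0.2913&0.0264\end{array}$$
The function $Y\mapsto(\sqrt Y-\kappa)_+^2$ is convex, with slope at most $1$. We bound it by its chords between these nodes, and by a line of slope $1$ beyond the last one. The chord between two values $Z_1^2$ and $Z_2^2$ has slope $1-2\kappa/(Z_1+Z_2)$, so the three slopes are less than $0.354$, $0.633$ and $0.770$. Integrating by parts,
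$$\int_0^1(Z-\kappa)_+^2d\bar M\le0.354\cdot0.476+0.633\cdot0.459+0.770\cdot0.265+0.027<0.691.$$
Since $\kappa^2<0.289$, the lemma follows.
\end{proof}

\end{document}
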